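\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\osc}{osc}

\title{Recurrence and transience of excited random walks\\
in ergodic cookie environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study excited random walks on $\Z$ and on strips $\Z\times\Gamma$
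in stationary ergodic environments whose cookies may push in either
direction. Let $\delta$ be the mean total drift stored in a column.
For boundedly many uniformly elliptic cookies, we prove that the walk
is recurrent if $|\delta|\leq1$ and transient in the direction of
$\delta$ otherwise. For $|\delta|\neq1$ a first-moment condition is
enough, and for $|\delta|<1$ we obtain a quenched invariance principle.
Earlier criteria required either cookies of one sign or independent
stacks on $\Z$. The main ingredient is a criterion for deterministic
environments which involves only cumulative sums. It needs no
pointwise bound on the number or strength of the cookies and no
spatial Markov property.
\end{abstract}

\noindent\textbf{Keywords.} Excited random walk; ergodic environment;
recurrence; strip; branching with migration; maximal inequality;
perturbed Brownian motion.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification.}
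Primary 60K37; secondary 60K35, 60J80, 60F17.

\section{Introduction}

Let $\Gamma$ be a finite connected graph with $b\geq1$ vertices, one
of which is called $i_0$, and let $S=\Z\times\Gamma$ be the Cartesian
product graph. The case $b=1$ is $S=\Z$. For $v=(x,i)$, write
$h(v)=x$ and $v^\pm=(x\pm1,i)$. The set $C_x=\{x\}\times\Gamma$ is
called column $x$.

A cookie environment $\omega$ assigns to each $v\in S$ and $k\geq1$ a
strictly positive probability vector $\omega(v,k,\cdot)$ on the
neighbors of $v$, called the $k$th cookie at $v$. The excited random
walk $X=(X_t,t\geq0)$ starts at $(0,i_0)$. On its $k$th visit to $v$
it jumps according to $\omega(v,k,\cdot)$. We write $P_\omega$ for its
law and put $Z_t=h(X_t)$. The walk is called recurrent if it visits
every vertex infinitely often. The model goes back to Benjamini and
Wilson \cite{BW03} and Zerner \cite{Zer05}; see \cite{KZ13} for a
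survey.

Define the drift and the size of a cookie by
\[
 d(v,k)=\omega(v,k,v^+)-\omega(v,k,v^-),\qquad
 s(v,k)=\max_{v'\sim v}\bigl|\log\bigl(\omega(v,k,v')\deg v\bigr)\bigr|.
\]
Then $|d(v,k)|\leq1\wedge2s(v,k)$, and a cookie has size zero exactly
when it prescribes a simple random walk step. Set
\begin{equation}\label{e1.1}
 w_x=\sum_{v\in C_x}\sum_{k\geq1}s(v,k),\quad
 \delta_x=\sum_{v\in C_x}\sum_{k\geq1}d(v,k),\quad
 r_x^M=\sum_{v\in C_x}\sum_{k>M}|d(v,k)|.
\end{equation}
We always assume that $w_x<\infty$ for all $x$. When $\omega$ is
random, its law $\bP$ is stationary and ergodic under horizontal
shifts, and
\begin{equation}\label{e1.2}
 \bE[w_0]<\infty.
\end{equation}
We put $\delta=\bE[\delta_0]$ and $\P=\bE[P_\omega(\cdot)]$. The usual
setting of boundedly many uniformly elliptic cookies is the special
case in which, for some constants $M$ and $A$,
\begin{equation}\label{e1.3}
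 s(v,k)=0\ \text{ for all }v\text{ and }k>M,\qquad w_0\leq A,
 \qquad\bP\text{-a.s.}
\end{equation}

Zerner \cite{Zer05} proved that on $\Z$, in an ergodic environment
with all drifts nonnegative, the walk is transient if and only if
$\delta>1$, apart from one degenerate case. In \cite{Zer06} he treated
strips with i.i.d.\ stacks, again with nonnegative drifts. Kosygina
and Zerner \cite{KZ08} allowed both signs on $\Z$ and proved that
recurrence is equivalent to $|\delta|\leq1$ for i.i.d.\ stacks of
bounded height. Their branching method has since been applied to
several kinds of infinite stacks, identical or i.i.d.\ along $\Z$
\cite{KOS16,KP17,Let21}.

For ergodic environments with both signs, Amir, Berger and Orenshtein
\cite{ABO16} proved a zero--one law for directional transience on
$\Z$, and Amir and Orenshtein \cite{AO16} found the threshold for the
environments left behind by walks in an i.i.d.\ environment. To our
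knowledge, it has remained open whether $\delta$ decides recurrence in
general, and on strips this has been open even for identical stacks.
Independence cannot be dropped as a matter of course: the criterion
$\delta>2$ for positive speed \cite{BS08,KZ08} fails in ergodic
environments, see \cite{MPV06,KZ13}.

Our first theorem answers the question on $\Z$ and on all strips.

\begin{theorem}\label{t1.1}
Let $\bP$ be stationary and ergodic and satisfy \eqref{e1.2}. Then,
$\P$-a.s.,
\[
 Z_t\to+\infty\ \text{ if }\delta>1,\qquad
 Z_t\to-\infty\ \text{ if }\delta<-1,\qquad
 X\text{ is recurrent if }|\delta|<1.
\]
If \eqref{e1.3} holds, then $X$ is also $\P$-a.s.\ recurrent when
$|\delta|=1$.
\end{theorem}

The second theorem identifies the scaling limit in the recurrent
phase. For i.i.d.\ stacks this limit was found by Dolgopyat
\cite{Dol11} with nonnegative drifts, and by Dolgopyat and Kosygina
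\cite{DK12} on $\Z$ with both signs.

\begin{theorem}\label{t1.2}
Let $\bP$ be stationary and ergodic and satisfy \eqref{e1.2}, and let
$|\delta|<1$. Put $\sigma^2=2b/\sum_{v\in C_0}\deg v$. For
$\bP$-a.e.\ $\omega$, under $P_\omega$, the process
$(Z_{\lfloor nt\rfloor}/(\sigma\sqrt n),t\geq0)$ converges in law,
locally uniformly, to the solution of
\begin{equation}\label{e1.4}
 \Xi_t=B_t+\delta\sup_{s\leq t}\Xi_s-\delta\inf_{s\leq t}\Xi_s,
\end{equation}
where $B$ is a standard Brownian motion.
\end{theorem}

\begin{remark}\label{r1.3}
Condition \eqref{e1.2} allows infinitely many cookies per site and
requires no ellipticity constant. For stacks of bounded height it says
that the logarithms of the transition probabilities are integrable.
We do not decide the case $|\delta|=1$ without \eqref{e1.3}, and we do
not treat vanishing transition probabilities. In these respects the
results of \cite{Zer05,KZ08} are not contained in ours.
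\end{remark}

Let us explain where the earlier arguments stop. Reflect the walk at
column $0$ and run it until it reaches column $n+1$. If $L_1$ is the
number of reflections and $D$ is the total drift of the cookies used,
then
\begin{equation}\label{e1.5}
 E_\omega[L_1]=n-E_\omega[D].
\end{equation}
This martingale identity is the basis of \cite{Zer05,Zer06}. If every
cookie were used, we would have $D=\sum_{x=1}^n\delta_x$, and the
threshold $1$ would appear at once. A transient walk, however, leaves
a positive proportion of the cookies unused. With nonnegative drifts
this can only decrease $D$. With both signs it gives no inequality.
Kosygina and Zerner \cite{KZ08} study instead the numbers of crossings
of successive edges in one excursion. On $\Z$ these form a branching
chain with migration, whose extinction is the end of the excursion.
For i.i.d.\ stacks the chain is homogeneous. In an ergodic environment
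its migration has an arbitrary profile, and on a strip the crossing
numbers are not a Markov chain.

Informally, the rescaled chain on $\Z$ is a Feller diffusion
$\dd U=\sqrt U\dd B+\dd a$ with
$a(t)=(2n)^{-1}\sum_{x\leq nt}\delta_x$. For increasing $a$, Hong and
Mytnik \cite[Theorem~1.4]{HM26} showed that such a diffusion has many
zeros as soon as its total immigration is small, whatever the profile.
They discard the times at which a one-sided maximal function is large,
prove uniform estimates at the remaining times, and bound the
discarded set by the weak-type maximal inequality. We borrow this
scheme. Their theorem does not apply directly, since our migration is
signed and we need the exact threshold. Its counterpart is the
following result, in which the environment is not random.

\begin{theorem}\label{t1.4}
Let $\omega$ be a deterministic environment such that
\begin{equation}\label{e1.6}
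 \bar w:=\sup_{n\geq1}\frac1n\sum_{x=1}^nw_x<\infty,\qquad
 \lim_{M\to\infty}\limsup_{n\to\infty}\frac1n\sum_{x=1}^nr_x^M=0.
\end{equation}
If $\liminf_{n\to\infty}n^{-1}\sum_{x=1}^n\delta_x<1$, then
$P_\omega(Z_t\to+\infty)=0$.
\end{theorem}

Only cumulative sums enter this statement. For nonnegative drifts on
$\Z$, a criterion of this kind is in \cite{Zer05}.

The proof runs as follows. We call a column good if all averages of
$w$ over windows beginning there are at most $A$. By the maximal
inequality, the other columns have density $O(1/A)$. If an excursion
can be ended by $k$ walkers entering from a good column, then it
really ends nearby with probability at least $e^{-C\sqrt k}$
(Lemma~\ref{l3.2}). We then use up the first $M$ cookies at every site
of every good column, working from right to left, and let each cookie
that points left release a new walker. This turns \eqref{e1.5} into an
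inequality for $\sum_x\delta_x$. The extinction estimate shows that,
if the walk is transient, the new walkers cause only boundedly many
reflections (Proposition~\ref{p3.5}). Under \eqref{e1.3} the procedure
also wastes a positive amount of drift per column, and this settles
the critical case. On $\Z$ the procedure is a branching chain
reflected above a fixed level, and the last step is in the spirit of
Loynes's argument for queues \cite{Loy62}.

\section{Killed walks}

\noindent\textit{Convention on constants.}
The letters $c$ and $C$ denote positive finite numbers which need not
be the same at each occurrence. They may depend on $\Gamma$, $A$, $M$
and $\bar w$. We write $\Delta$ for the maximal degree of $S$.

\medskip

Under $P_\omega$, attach to each $(v,k)$ an arrow from $v$ to a
neighbor chosen with law $\omega(v,k,\cdot)$, independently for
different pairs. A walker at $v$ moves along the first unused arrow at
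$v$. A single walker started at $(0,i_0)$ is then the process $X$.
Let $\cF_x$ be generated by the arrows in the columns up to $x$, and
let $P^0$ be the law of the arrows when all cookies have size zero. If
an event $F$ depends only on the arrows in a finite set $I$ of
columns, then
\begin{equation}\label{e2.1}
 e^{-\sum_{x\in I}w_x}P^0(F)\leq P_\omega(F)
 \leq e^{\sum_{x\in I}w_x}P^0(F).
\end{equation}
In particular, almost surely each vertex has infinitely many arrows to
each neighbor, and we work on this event. A walker who visits one
vertex infinitely often therefore does the same at its neighbors.

To put a \emph{wall} at $a\in\Z$ means to redirect all left arrows in
$C_{a+1}$ to $(a+1,i_0)$. The use of such an arrow is called a
\emph{return}, and it still counts as a horizontal step $-1$. The
\emph{reflected walk} with wall $a$ is the walker started at
$(a+1,i_0)$ in this system.

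A \emph{run} in a set $K\subset S$ starts with all arrows unused and
consists of finitely many walkers, released one after another at
vertices of $K$. Each is killed on leaving $K$, and the last may be
interrupted. The run is \emph{complete} if all its walkers leave $K$.
The next lemma is the standard least action principle
\cite{DF91,BL16}. It holds with or without a wall.

\begin{lemma}\label{l2.1}
Consider two runs in $K$. Suppose that the second is complete and
releases at each vertex at least as many walkers as the first. Then
every arrow used by the first run is used by the second.
\end{lemma}

The proof is in Appendix~\ref{a1}. For $a\in\Z$ and $k\geq1$, consider
the run in $\{h>a\}$, without a wall, which releases $k$ walkers at
each vertex of $C_{a+1}$ in a fixed order. Let $Y_a(k)$ be the largest
column it visits if it is complete, and let $Y_a(k)=\infty$ otherwise.
Set
\[
 \cE_a=\{Y_a(k)=\infty\text{ for some }k\}.
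\]
Let $\cE^+=\cE_0$, and let $\cE^-$ be its mirror image.

\begin{proposition}\label{p2.2}
For each $\omega$, the following hold up to $P_\omega$-null sets.
\begin{enumerate}
\item[(a)] All the events $\cE_a$ coincide, and
$P_\omega(\cE^+)\in\{0,1\}$. For every wall, $\cE^+$ is the event that
the reflected walk makes finitely many returns.
\item[(b)] Either $X$ is recurrent and neither $\cE^+$ nor $\cE^-$
occurs, or $Z_t\to+\infty$ and $\cE^+$ occurs, or $Z_t\to-\infty$ and
$\cE^-$ occurs.
\end{enumerate}
If $\bP$ is stationary and ergodic, then $\P(\cE^+)\in\{0,1\}$.
\end{proposition}

\begin{proof}
Consider either $X$ and $a\geq0$, or a reflected walk with wall less
than $a$. The successive sojourns of this walk in $\{h>a\}$ are
walkers released in $C_{a+1}$.

If the column of the walk tends to $+\infty$, there are finitely many
sojourns and they use infinitely many arrows. By Lemma~\ref{l2.1},
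$\cE_a$ occurs. If the walk visits every vertex of $C_a$ infinitely
often, then all sojourns are finite and infinitely many of them begin
at each vertex of $C_{a+1}$. By Lemma~\ref{l2.1}, $\cE_a$ fails.

A reflected walk either tends to $+\infty$ with finitely many returns,
or visits every vertex to the right of its wall infinitely often and
makes infinitely many returns. Since the wall is arbitrary, all
$\cE_a$ coincide with each other and with the first alternative. The
event $\cE_a$ depends only on the columns beyond $a$, so Kolmogorov's
zero--one law completes (a). Part (b) follows because $X$ is either
recurrent or visits each column finitely often. Finally, (a) shows
that $P_\omega(\cE^+)$ is a shift-invariant function of $\omega$.
\end{proof}

Fix an integer $M\geq2$. At a given moment, a column is
\emph{unfinished} if one of the first $M$ arrows at one of its
vertices is unused. Call $u:C_x\to\{0,1,\dots\}$ \emph{admissible} if,
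for all adjacent $v,v'\in C_x$, at most $u(v')$ of the first $u(v)$
arrows at $v$ point to $v'$. The numbers of used arrows are admissible
whenever all these arrows were used by walkers and no walker has
stopped in $C_x$. Define
\begin{equation}\label{e2.2}
 N_x=bM+\sup\Big\{\sum_{v\in C_x}u(v):
 u\text{ is admissible},\ \min u<M\Big\}.
\end{equation}
This variable depends only on the arrows in $C_x$.

\begin{lemma}\label{l2.3}
For all $x$ and $k$, $P_\omega(N_x\geq k)\leq Ce^{w_x-ck}$.
\end{lemma}

This is also proved in Appendix~\ref{a1}.

\section{Branching with inhomogeneous migration}

In this section $\omega$ is a deterministic environment with
$\bar w<\infty$. We put a wall at $0$ and write $o=(1,i_0)$.

\subsection{Maximal estimate}

For $A>0$, define the set of good columns
\begin{equation}\label{e3.1}
 G_A=\Big\{y\geq1:\sum_{x=y}^{y+m-1}w_x\leq Am
 \text{ for all }m\geq1\Big\}.
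\end{equation}
The following is a discrete form of \cite[Lemma~3.4]{HM26}. Its proof
is in Appendix~\ref{a1}.

\begin{lemma}\label{l3.1}
If $A\geq2\bar w$, then
$\#(\{1,\dots,n\}\setminus G_A)\leq2\bar wn/A$ for all $n$.
\end{lemma}

\subsection{Extinction estimate}

For $y\geq2$, a \emph{$y$-run} is a run in $C_1\cup\dots\cup C_{y-1}$
whose first walker starts at $o$ and whose other walkers, called
immigrants, start in $C_{y-1}$. For $j\geq1$, let $U_y^j$ be the least
number of immigrants in a $y$-run with at least $j$ returns, with
$\min\emptyset=\infty$. It is $\cF_{y-1}$-measurable. On $\Z$,
$(U_y^1)$ is the branching chain described in the introduction.

Let $H^j$ be the largest column visited by the reflected walk before
its $j$th return, with $H^j=\infty$ if there is no such return. Then
\begin{equation}\label{e3.2}
 \{U_y^j\geq1\}=\{H^j\geq y\}.
\end{equation}

\begin{lemma}\label{l3.2}
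Let $y\in G_A$, $y\geq2$, $k\geq1$ and $m=\lceil\sqrt k\rceil$. On the
event $\{1\leq U_y^j\leq k\}$,
\[
 P_\omega(y\leq H^j<y+m\mid\cF_{y-1})\geq e^{-Cm}.
\]
\end{lemma}

\begin{proof}
Fix the arrows in the columns below $y$, with $1\leq U_y^j\leq k$. The
event in question then depends only on the columns $y,\dots,y+m-1$. By
\eqref{e2.1} and \eqref{e3.1}, at the cost of a factor $e^{-Am}$ we
may assume that the arrows in all columns from $y$ onward have law
$P^0$.

The sojourns of the reflected walk in $\{h\geq y\}$ are now simple
random walk excursions, each ending with a step into $C_{y-1}$. Call
an excursion short if it does not reach column $y+m$. Given the past,
an excursion is short with probability exactly $m/(m+1)$. For each
$v\in C_{y-1}$, it is short and ends at $v$ with probability at least
$q=\Delta^{-b}$, since it can move inside $C_y$ to $v^+$ and then step
left.

Let $\tau$ be the number of excursions begun before the $j$th return.
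It is a stopping time for the sequence of excursions. The moves of the
walk in the columns below $y$ form a $y$-run, with one immigrant for
each excursion. Suppose that at least $k$ excursions have ended at
every vertex of $C_{y-1}$. Compare with a $y$-run attaining $U_y^j$.
By Lemma~\ref{l2.1}, the $j$th return has occurred by the time the
walk is next in $C_y$.

Let $\widetilde P$ be the law under which each excursion in turn is
conditioned to be short. The preceding paragraph gives
$\widetilde E[\tau]\leq bk/q$. By Jensen's inequality, the probability
that the first $\tau$ excursions are all short is
\[
 \widetilde E\Big[\Big(\frac m{m+1}\Big)^{\tau}\Big]
 \geq\exp\{-\widetilde E[\tau]/m\}\geq e^{-bm/q}.
\]
On that event $y\leq H^j<y+m$.
\end{proof}

\begin{proposition}\label{p3.3}
Almost surely, for every $j\geq1$, there are only finitely many
$y\in G_A$, $y\geq2$, such that $1\leq U_y^j\leq N_y$.
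\end{proposition}

\begin{proof}
The sums over $y$ below run over $G_A\setminus\{1\}$. With
$m=\lceil\sqrt k\rceil$, Lemma~\ref{l3.2} gives
\[
 \sum_yP_\omega(1\leq U_y^j\leq k)
 \leq e^{Cm}\sum_yP_\omega(y\leq H^j<y+m)\leq me^{Cm}.
\]
The variable $N_y$ is independent of $U_y^j$, and $w_y\leq A$ for
$y\in G_A$. Hence, by Lemma~\ref{l2.3},
\[
 \sum_yP_\omega(1\leq U_y^j\leq N_y)
 \leq\sum_{k\geq1}Ce^{A-ck}\lceil\sqrt k\rceil
 e^{C\lceil\sqrt k\rceil}<\infty.
\]
Apply the Borel--Cantelli lemma.
\end{proof}

\subsection{Moment estimate}

Given $n\geq1$ and a set $G$ of columns, the \emph{filling procedure}
consists of the following stages.
\begin{itemize}
\item Stage $n+1$. Run the reflected walk from $o$ until it reaches
$C_{n+1}$.
\item Stage $y$, for $y=n,n-1,\dots,1$ in this order. If $y\notin G$,
or if $C_y$ is not unfinished, do nothing. Otherwise we \emph{fill}
$C_y$: in a fixed order, use every unused arrow among the first $M$ at
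each vertex of $C_y$. If the arrow points left, release a walker at
its head and run it until it is in $C_y$. Discard the other arrows.
\end{itemize}
When $y=1$, the released walker starts at $o$ and stops at once. Let
$R_x$ and $L_x$ be the total numbers of right and left arrows used in
$C_x$, including discarded ones. Let $J_x\leq bM$ be the number of
discarded right arrows in $C_x$, and let $D$ be the sum of $d(v,k)$
over all used arrows. Thus $L_1$ is the number of returns and
$L_{n+1}=0$. We add a superscript $(n)$ when $n$ varies.

\begin{proposition}\label{p3.4}
For every $n$ and $G$,
\begin{equation}\label{e3.3}
 E_\omega[L_1]=n+\sum_{x=1}^nE_\omega[J_x]-E_\omega[D],
 \qquad E_\omega[L_1^2]\leq Cn^2.
\end{equation}
\end{proposition}

\begin{proof}
Fix $1\leq x\leq n$. The first walker crosses from $C_x$ to $C_{x+1}$
once more than it crosses back. Each later walker, together with the
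arrow that released it, starts and ends in the same column. Therefore
\begin{equation}\label{e3.4}
 R_x-L_{x+1}=1+J_x.
\end{equation}

The procedure reveals the arrows one at a time, and the index $(v,k)$
of the next arrow is determined by those already revealed. The total
number revealed has finite mean. Indeed, there are at most $1+bMn$
walkers, under $P^0$ each is a finite Markov chain run until
absorption, and \eqref{e2.1} applies. Subtract $d(v,k)$ from the
horizontal step of each used arrow and sum. By optional stopping,
\[
 Q:=\sum_{x=1}^n(R_x-L_x)-D
\]
satisfies $E_\omega[Q]=0$ and $E_\omega[Q^2]\leq E_\omega[T]$, where
$T=\sum_{x=1}^n(R_x+L_x)$. Summing \eqref{e3.4} gives
\begin{equation}\label{e3.5}
 L_1=n+\sum_{x=1}^nJ_x-D-Q,
\end{equation}
and the first assertion follows.

For the second, \eqref{e3.4} also gives
\[
 T+2\sum_{x=1}^nx(R_x-L_x)
 =\sum_{x=1}^n(2x+1)(R_x-L_{x+1})-L_1\leq(1+bM)(n+1)^2.
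\]
By optional stopping again, the mean of $\sum_xx(R_x-L_x)$ is the mean
of the sum of $h(v)d(v,k)$ over the used arrows. The latter sum is at
most $2\bar wn^2$ in absolute value. Hence $E_\omega[T]\leq Cn^2$.
Since $|D|\leq2\bar wn$ and $J_x\leq bM$, the claim follows from
\eqref{e3.5}.
\end{proof}

\begin{proposition}\label{p3.5}
Let $G=G_A$. Almost surely on $\cE^+$, $\sup_nL_1^{(n)}<\infty$.
\end{proposition}

\begin{proof}
On $\cE^+$, choose $j$ larger than the total number of returns of the
reflected walk. Then $H^j=\infty$. By \eqref{e3.2} and
Proposition~\ref{p3.3}, there is $y_0\geq1$ such that
\begin{equation}\label{e3.6}
 U_y^j>N_y\qquad\text{for all }y\in G_A,\ y>y_0.
\end{equation}
Neither $j$ nor $y_0$ depends on $n$.

If no column is filled, then $L_1<j$. Otherwise let $y$ be the
smallest filled column. At the start of stage $y$, the arrows of $C_y$
have been used only by walkers, none of whom has stopped there, and
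$C_y$ is unfinished. Stage $y$ uses at most $bM$ further arrows of
$C_y$, and the later stages do nothing. By \eqref{e2.2},
\[
 L_y\leq N_y.
\]
If $y=1$, this bounds $L_1$. If $y\geq2$, no column below $y$ is
filled, so all the moves made in those columns form a $y$-run with
$L_y\leq N_y$ immigrants and $L_1$ returns. For $y>y_0$, \eqref{e3.6}
gives $L_1<j$. For $2\leq y\leq y_0$, there are only finitely many
complete $y$-runs with at most $N_y$ immigrants. Each has finitely
many returns, and their maximum does not depend on $n$.
\end{proof}

\subsection{Proof of Theorem \ref{t1.4}}

We prove a slightly sharper statement, which will also be used at the
critical point.

\begin{theorem}\label{t3.6}
Suppose that $\bar w<\infty$ and $P_\omega(\cE^+)=1$. For every
$M\geq2$ and $A>0$, the filling procedure with $G=G_A$ satisfies
\begin{equation}\label{e3.7}
 \liminf_{n\to\infty}\frac1n\sum_{x=1}^n
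 \Big(\delta_x+r_x^M+bM\1_{\{x\notin G_A\}}
 -E_\omega[J_x^{(n)}]\Big)\geq1.
\end{equation}
\end{theorem}

\begin{proof}
By Proposition~\ref{p3.5}, $L_1^{(n)}/n\to0$ almost surely. By
\eqref{e3.3}, this sequence is bounded in $L^2$. Hence
$E_\omega[L_1^{(n)}]=o(n)$. When the procedure ends, no good column in
$[1,n]$ is unfinished, so
\[
 D\leq\sum_{x=1}^n\big(\delta_x+r_x^M+bM\1_{\{x\notin G_A\}}\big).
\]
Insert these two facts in the identity in \eqref{e3.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
Suppose that $P_\omega(\cE^+)=1$. For $A\geq2\bar w$,
Theorem~\ref{t3.6} and Lemma~\ref{l3.1} give
\[
 \liminf_{n\to\infty}\frac1n\sum_{x=1}^n\delta_x
 \geq1-\limsup_{n\to\infty}\frac1n\sum_{x=1}^nr_x^M
 -\frac{2bM\bar w}{A}.
\]
Let $A\to\infty$ and then $M\to\infty$. By \eqref{e1.6}, the left side
is at least $1$, contrary to the hypothesis. Therefore
$P_\omega(\cE^+)=0$, and Proposition~\ref{p2.2}(b) applies.
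\end{proof}

\section{Drift estimates in ergodic environments}

From now on $\bP$ is stationary and ergodic and satisfies
\eqref{e1.2}. The arrows can be generated from $\omega$ and an
independent i.i.d.\ family of uniform variables. The environment and
the arrows are therefore jointly stationary and ergodic under $\P$.
Birkhoff's theorem and the bound $r_0^M\leq2w_0$ show that
\eqref{e1.6} holds $\bP$-a.s., and that $\bE[r_0^M]\to0$ as
$M\to\infty$.

\begin{proposition}\label{p4.1}
Suppose that $\P(\cE^+)=0$, and fix $M\geq2$. Consider either $X$ or
the reflected walk with wall $0$, and assume that it reaches $C_n$.
Let $K_n$ be the number of columns in $[1,n-1]$ that are unfinished
when it first does so. Then $K_n\leq K_n^*$, where $K_n^*/n\to0$
$\P$-a.s.\ and in $L^1$. Moreover, $\delta\leq1$.
\end{proposition}

\begin{proof}
The variables $V_x=Y_x(N_x)-x$ are stationary, ergodic and almost
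surely finite. If $C_x$ is unfinished when the walk first reaches
$C_n$, then by \eqref{e2.2} the walk has made at most $N_x$ steps from
$C_x$ to $C_{x+1}$. Lemma~\ref{l2.1} gives $V_x\geq n-x$. Thus, for
every $m$,
\[
 K_n\leq K_n^*:=\#\{1\leq x<n:V_x\geq n-x\}
 \leq m+\#\{1\leq x<n:V_x\geq m\}.
\]
By Birkhoff's theorem, $\limsup_nK_n^*/n\leq\P(V_0\geq m)$ almost
surely. Let $m\to\infty$. Convergence in $L^1$ follows since
$K_n^*\leq n$.

Now apply Proposition~\ref{p3.4} with $G=\emptyset$. It gives
$E_\omega[D]\leq n$. On the other hand,
\[
 D\geq\sum_{x=1}^n(\delta_x-r_x^M)-bMK_{n+1}^*.
\]
Average under $\P$, divide by $n$ and let $n\to\infty$. We obtain
$\delta-\bE[r_0^M]\leq1$. Finally let $M\to\infty$.
\end{proof}

\begin{proposition}\label{p4.2}
If \eqref{e1.3} holds and $\P(\cE^+)=1$, then $\delta>1$.
\end{proposition}

\begin{proof}
Take $M\geq2$ and $A$ as in \eqref{e1.3}. Then all columns are good
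and $r_x^M=0$. For $a\in\Z$, translate the filling procedure so that
its wall is at $a$, and let $\Lambda_a$ be the supremum over $n$ of
its number of returns. This is a stationary sequence, and $\Lambda_a$
depends only on the arrows beyond column $a$. It is almost surely
finite by Propositions~\ref{p2.2}(a) and~\ref{p3.5}. Choose an integer
$k\geq M$ with $\P(\Lambda_0<k)>0$.

Fix a spanning tree of $\Gamma$ rooted at $i_0$. Let $F_x$ be the
event that the following hold.
\begin{enumerate}
\item[(i)] The first $M$ arrows at each vertex of $C_x$ point right.
\item[(ii)] The first $k$ arrows at $(x+1,i_0)$ point right. For
$i\neq i_0$, the first $k$ arrows at $(x+1,i)$ point to $(x+1,i')$,
where $i'$ is the parent of $i$.
\item[(iii)] $\Lambda_{x+1}<k$.
\end{enumerate}
Under $P_\omega$ these three conditions are independent. By
\eqref{e2.1}, each of the first two has probability at least
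$e^{-A}\Delta^{-bk}$. Hence $\P(F_0)>0$.

We claim that $J_x^{(n)}\geq1$ on $F_x$ whenever $1\leq x\leq n-2$. By
(i), the first walker steps right on its first visit to $C_x$. By
(ii), each of the first $k$ walkers to enter $C_{x+1}$ is led to
$(x+2,i_0)$, using at most one arrow at each vertex. For these
entries, $C_{x+1}$ acts as a wall. By (iii), the translated procedure
requires at most $1+\Lambda_{x+1}\leq k$ entries. So during the stages
$n+1,\dots,x+2$ the two procedures agree beyond column $x+1$, and no
walker comes back to $C_x$. Stage $x+1$ uses no left arrow, since
$M\leq k$. At the start of stage $x$, exactly one arrow of $C_x$ has
therefore been used. By (i), $J_x^{(n)}=bM-1\geq1$, as claimed.

It follows that $E_\omega[J_x^{(n)}]\geq P_\omega(F_x)$ for
$1\leq x\leq n-2$. Theorem~\ref{t3.6} and Birkhoff's theorem give
$\delta\geq1+\P(F_0)>1$.
\end{proof}

\subsection{Proofs of Theorems \ref{t1.1} and \ref{t1.2}}

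\begin{proof}[Proof of Theorem \ref{t1.1}]
Recall that $\P(\cE^+)\in\{0,1\}$. If $\delta>1$, it equals $1$ by
Proposition~\ref{p4.1}. If $\delta<1$, it equals $0$ by
Theorem~\ref{t3.6} and Lemma~\ref{l3.1}, exactly as in the proof of
Theorem~\ref{t1.4}. If $\delta=1$ and \eqref{e1.3} holds, it equals
$0$ by Proposition~\ref{p4.2}. By reflection, the same statements hold
for $\cE^-$ and $-\delta$. Proposition~\ref{p2.2}(b) now gives every
assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
The passage to the limit follows \cite{Dol11,DK12}; the new input is
\eqref{e4.1} below. Write $Z_t=Q_t+D_t$, where $D_t$ is the total
drift of the cookies used by time $t$. Then $Q$ is a
$P_\omega$-martingale with bounded increments of conditional variance
at most $1$. Let $\overline Z_t$ and $\underline Z_t$ be the running
maximum and minimum of $Z$, and put
$\cR_t=\overline Z_t-\underline Z_t$.

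By Theorem~\ref{t1.1}, $\overline Z_t\to\infty$,
$\underline Z_t\to-\infty$ and $\P(\cE^\pm)=0$. Fix $M$. By
Proposition~\ref{p4.1} and its mirror image, almost surely only
$o(\cR_t)$ of the columns in $[\underline Z_t,\overline Z_t]$ are
unfinished at time $t$. Birkhoff's theorem then gives
$\limsup_t|D_t-\delta\cR_t|/\cR_t\leq\bE[r_0^M]$. Letting
$M\to\infty$, we obtain
\begin{equation}\label{e4.1}
 Z_t=Q_t+\delta\cR_t+\eps_t,\qquad
 \max_{s\leq t}|\eps_s|=o(\cR_t)\quad\text{a.s.}
\end{equation}
Fix $\omega$ for which this holds $P_\omega$-a.s.\ and the two-sided
averages of $w$ are bounded.

Let $I\subset[0,t]$ be a time interval. Between two times at which $Z$
attains its minimum and its maximum on $I$, one of $\overline Z$ and
$\underline Z$ is constant, and the other changes by at most the
oscillation $\osc_IZ$. Hence
\begin{equation}\label{e4.2}
 (1-|\delta|)\osc_IZ\leq\osc_IQ+2\max_{s\leq t}|\eps_s|.
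\end{equation}
Take $I=[0,n]$ and use Doob's inequality. It follows that
$\cR_n/\sqrt n$ is tight, and so $\max_{s\leq n}|\eps_s|/\sqrt n\to0$
in probability.

We next compute the predictable quadratic variation of $Q$. A step
that uses the cookie $(v,k)$ has a law within $Cs(v,k)$ of a simple
random walk step in total variation. Its contribution to
$\langle Q\rangle$ is $2/\deg v+O(s(v,k))$. The sizes of the cookies
used by time $n$ sum to at most
$\sum_{x=\underline Z_n}^{\overline Z_n}w_x$, which is $O(\sqrt n)$ in
probability. For simple random walk on $S$, the $\Gamma$-coordinate is
an irreducible chain. Let $\Pi$ be its transition matrix. Its
invariant law is proportional to the degree in $S$, and under this law
$2/\deg$ has mean $\sigma^2$. Choose $g$ on $\Gamma$ with
$g-\Pi g=2/\deg-\sigma^2$. Applying Doob's decomposition to $g$ along
$X$ shows that $\sum_{t<n}(2/\deg X_t-\sigma^2)$ is a martingale with
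bounded increments plus an error that is $O(\sqrt n)$ in probability.
Thus $\langle Q\rangle_n/n\to\sigma^2$ in probability.

By the martingale central limit theorem \cite[Theorem~7.1.4]{EK86},
$Q_{\lfloor n\cdot\rfloor}/(\sigma\sqrt n)$ converges in law to a
standard Brownian motion. By \eqref{e4.2}, the rescaled pair $(Z,Q)$
is tight, with continuous limit points $(\Xi,B)$. By \eqref{e4.1},
each limit point satisfies \eqref{e1.4}. The rescaled martingales are
bounded in $L^2$ at each time, so $B$ is a martingale, and hence a
Brownian motion, in the filtration of $(\Xi,B)$. For $\alpha,\beta<1$
the equation $\Xi=B+\alpha\sup\Xi+\beta\inf\Xi$ has a pathwise unique
solution, adapted to $B$ \cite{CD99}; see also \cite{PW97}. Taking
$\alpha=\delta$ and $\beta=-\delta$ identifies the limit.
\end{proof}

\appendix
\section{Auxiliary lemmas}\label{a1}

\subsection{Lemma \ref{l2.1}}

\begin{proof}[Proof of Lemma \ref{l2.1}]
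Let $u(v)$ be the number of arrows used at $v$ in the second run.
Since that run is complete, $u(v)$ is the number of walkers it
releases at $v$ plus the number of its used arrows with head $v$.
Suppose that the first run uses some other arrow, and consider the
first time it is about to do so, say at $v$. It has then been at $v$
exactly $u(v)+1$ times. But so far it has used only arrows of the
second run, and it has released no more walkers at $v$ than the second
run. It has therefore been at $v$ at most $u(v)$ times, a
contradiction.
\end{proof}

\subsection{Lemma \ref{l2.3}}

\begin{proof}[Proof of Lemma \ref{l2.3}]
By \eqref{e2.1}, we may work under $P^0$. Let $k_0$ be the least
integer at least $M$ such that, for all $k\geq k_0$, each vertex of
$C_x$ has at least $k/(2\Delta)$ of its first $k$ arrows pointing to
each neighbor. Hoeffding's inequality and a union bound give
$P^0(k_0\geq k)\leq Ce^{-ck}$.

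Let $u$ be admissible and let $v,v'\in C_x$ be adjacent. Then either
$u(v)<k_0$ or $u(v)\leq2\Delta u(v')$. If $\min u<M$, iterating along
paths in $\Gamma$ gives $\max u\leq(2\Delta)^{b-1}k_0$. Hence
$N_x\leq bM+b(2\Delta)^{b-1}k_0$.
\end{proof}

\subsection{Lemma \ref{l3.1}}

\begin{proof}[Proof of Lemma \ref{l3.1}]
For each $y\in\{1,\dots,n\}\setminus G_A$, choose an integer interval
$I_y=[y,y+m-1]$ with $\sum_{x\in I_y}w_x>Am$. This sum is at most
$\bar w(y+m-1)$ and $A\geq2\bar w$, so $m<y$ and $I_y\subset[1,2n]$.
Select $I_y$ for the smallest such $y$, then for the smallest such $y$
not yet covered, and so on. The selected intervals are disjoint and
cover $\{1,\dots,n\}\setminus G_A$. Their total number of points is at
most $A^{-1}\sum_{x=1}^{2n}w_x\leq2\bar wn/A$.
\end{proof}

\end{document}
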